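\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\phii}{\varphi}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vcap}{cap}
\DeclareMathOperator{\BCap}{Cap}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator*{\esssup}{ess\,sup}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}

\begin{document}

\title[The Wiener criterion for quasiminimizers]{The Wiener criterion for minimizers and quasiminimizers in doubling metric measure spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 31E05; Secondary 30L15, 46E36, 49N60}
\keywords{Wiener criterion, quasiminimizer, Kellogg property, Besov capacity, hyperbolic filling, metric measure space}

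\begin{abstract}
In a complete doubling metric measure space supporting a $p$-Poincar\'e inequality, we characterize the boundary points at which all $Q$-quasiminimizers attain their continuous boundary data. The criterion is the divergence of a Wiener integral in which the capacity carries the exponent $\beta/(p-1)$, where $\beta\ge1$ solves
\[
Q=\frac{\beta^p}{1+p(\beta-1)}.
\]
For $Q=1$ this proves the necessity part of the Wiener criterion for $p$-harmonic functions defined by upper gradients. For $Q>1$ it shows, already in $\R^n$, that regularity depends on $Q$ and that the Kellogg property fails. Hyperbolic fillings give a version in terms of Besov capacities, with no regularity assumption on the boundary.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,d,\mu)$ be a complete metric space with a doubling measure, supporting a $p$-Poincar\'e inequality for some $1<p<\infty$. We study the boundary behavior of \emph{$Q$-quasiminimizers}, $Q\ge1$, in a bounded open set $\Omega\subset X$. These are the functions $u\in N^{1,p}_\loc(\Omega)$ such that
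\begin{equation}\label{eq:qm}
\int_{\{\phii\ne0\}}g_u^p\,d\mu\le Q\int_{\{\phii\ne0\}}g_{u+\phii}^p\,d\mu\qquad\text{for all }\phii\in N^{1,p}_0(\Omega),
\end{equation}
where $g_u$ is the minimal $p$-weak upper gradient; see Section~\ref{sec:prelim}. Quasiminimizers were introduced by Giaquinta and Giusti \cite{GG}. By Kinnunen and Shanmugalingam \cite{KS}, they have continuous representatives, which we always use. The case $Q=1$ gives the $p$-harmonic functions.

Our starting point is the trace theory of Caama\~no and Kline \cite{CK}. It assigns boundary values to Besov functions on a doubling space, as limits of averages at almost every point of a codimension Ahlfors regular boundary. It was motivated by the nonlocal Dirichlet problems of \cite{CKKSS,KLS}, which are solved by $p$-harmonic functions on a hyperbolic filling. A trace theorem does not decide whether a solution attains its data at a given point. In \cite{KLS} this is proved when the boundary is codimension regular and uniformly perfect. Here we answer the question for arbitrary boundaries, and for every space $X$ as above. We treat all $Q\ge1$, because the class of all quasiminimizers is unchanged when the metric and the measure are replaced by comparable ones.

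Assume that $C_p(X\setminus\Omega)>0$, where $C_p$ is the Sobolev capacity. We call $x_0\in\partial\Omega$ \emph{$Q$-regular} if $\lim_{\Omega\ni x\to x_0}u(x)=f(x_0)$ whenever $f\in N^{1,p}(X)$ is continuous and $u$ is a $Q$-quasiminimizer in $\Omega$ with $u-f\in N^{1,p}_0(\Omega)$. Write $B_r=B(x_0,r)$. In $\R^n$, the point $x_0$ is $1$-regular if and only if
\begin{equation}\label{eq:classical}
\int_0^1\left(\frac{\vcap_p(B_r\setminus\Omega,B_{2r})}{\vcap_p(B_r,B_{2r})}\right)^{1/(p-1)}\frac{dr}{r}=\infty,
\end{equation}
where $\vcap_p$ is the variational capacity. This is due to Wiener \cite{W} for $p=2$, and to Maz'ya \cite{Maz} and Kilpel\"ainen--Mal\'y \cite{KM} in general. In metric spaces \eqref{eq:classical} is sufficient, see \cite{BMS,JB08} and \cite[Chapter~11]{BB}. Its necessity is known for Cheeger $p$-harmonic functions \cite{BBL2}, whose energy comes from an inner product. For the upper gradient energy, a weaker necessary condition was obtained in \cite{JB09}.

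For $Q>1$, sufficient conditions were given by Ziemer \cite{Z}, J.~Bj\"orn \cite{JB02,JB16} and DiBenedetto--Gianazza \cite{DG}. The closest to our work is \cite{JB16}, which builds on estimates of Martio \cite{Ma1}. Let $\beta=\beta(Q)$ be the unique solution in $[1,\infty)$ of
\begin{equation}\label{eq:beta}
Q=\frac{\beta^p}{1+p(\beta-1)}.
\end{equation}
It is shown in \cite{JB16} that in $\R^n$, condition \eqref{eq:classical} with the exponent $\beta/(p-1)+\eps$, for some $\eps>0$, implies $Q$-regularity. To our knowledge, it has remained open whether $Q$-regularity depends on $Q$ at all. The same goes for the Kellogg property, which asserts that the irregular points form a set of capacity zero; see \cite{AB}.

Our main result is an exact criterion for every $Q$. Put
\[
G(r)=\int_r^1\left(\frac{t}{\mu(B_t)}\right)^{1/(p-1)}dt.
\]
This is the size of the Green function at distance $r$ from its pole $x_0$, see \cite{BBLe}.

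\begin{thm}\label{thm:main}
Let $\Omega\subset X$ be a bounded open set with $C_p(X\setminus\Omega)>0$, let $x_0\in\partial\Omega$, let $Q\ge1$, and let $\beta$ be given by \eqref{eq:beta}. Then $x_0$ is $Q$-regular if and only if $C_p(\{x_0\})>0$ or
\begin{equation}\label{eq:criterion}
\int_0^{1/2}C_p(B_r\setminus\Omega)^{\beta/(p-1)}\,G(r)^{\beta-1}\,|G'(r)|\,dr=\infty.
\end{equation}
\end{thm}

Sufficiency is proved in Section~\ref{sec:suff} and necessity in Section~\ref{sec:nec}. The case $Q=1$ completes the Wiener criterion in metric spaces:

\begin{cor}\label{cor:wiener}
Under the assumptions of Theorem~\ref{thm:main}, the point $x_0$ is regular for $p$-harmonic functions if and only if \eqref{eq:classical} holds.
\end{cor}

In $\R^n$, condition \eqref{eq:criterion} reads
\begin{equation}\label{eq:euclid}
\int_0^{1/2}\left(\frac{C_p(B_r\setminus\Omega)}{r^{n-p}}\right)^{\beta/(p-1)}\frac{dr}{r}=\infty\qquad\text{if }p<n.
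\end{equation}
For $p=n$ it reads $\int_0^{1/2}C_n(B_r\setminus\Omega)^{\beta/(n-1)}(\log\frac1r)^{\beta-1}\frac{dr}r=\infty$. Both questions above can now be answered.

\begin{cor}\label{cor:examples}
Let $X=\R^n$ and $1<p<n$.
\begin{enumerate}
\item[(i)] For each $Q_0\ge1$ there is a domain with a boundary point that is $Q$-regular exactly when $Q\le Q_0$.
\item[(ii)] For $n=3$ and $p=2$, the origin is $1$-regular for the domain
\[
B(0,1)\setminus\{x:x_3\ge0,\ |(x_1,x_2)|\le x_3^2\},
\]
but it is not $Q$-regular for any $Q>1$.
\item[(iii)] There is a domain $\Omega$ and a compact set $E\subset\partial\Omega$ with $C_p(E)>0$ such that no point of $E$ is $Q$-regular for any $Q>1$.
\end{enumerate}
\end{cor}

We next return to the setting of \cite{CK,KLS}. Let $(Z,d,\nu_Z)$ be a bounded, locally compact, non-complete metric space with a doubling measure, and put $\partial Z=\overline Z\setminus Z$. Let $0<\alpha<1$, let $\BCap_{\alpha,p}$ be the capacity of the Besov space $B^\alpha_{p,p}(\overline Z)$, and let $Y$ be the hyperbolic filling whose trace space is $B^\alpha_{p,p}(\overline Z)$; see Section~\ref{sec:fill}.

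\begin{cor}\label{cor:besov}
Suppose that $\BCap_{\alpha,p}(\partial Z)>0$. Let $\xi\in\partial Z$, and put
\[
G_\alpha(r)=\int_r^1\left(\frac{t^{\alpha p}}{\nu_Z(B(\xi,t))}\right)^{1/(p-1)}\frac{dt}t.
\]
Then $\xi$ is $Q$-regular for $Y\setminus\partial Z$ if and only if $\BCap_{\alpha,p}(\{\xi\})>0$ or
\[
\int_0^{1/2}\BCap_{\alpha,p}(B(\xi,r)\cap\partial Z)^{\beta/(p-1)}\,G_\alpha(r)^{\beta-1}\,|G_\alpha'(r)|\,dr=\infty.
\]
\end{cor}

The main difficulty is necessity. Powers $v^\beta$ of $p$-harmonic functions are the model $Q$-quasiminimizers \cite{BBpow,JB16}, but one such power only accounts for one scale. Quasiminimizers cannot be added, and taking minima increases their constant. We therefore work with a differential inequality of Riccati type. It is local, it is stable under minima, and it implies the quasisuperminimizing property with exactly the constant $Q$. This lets us join infinitely many scales without loss. A connection between Riccati type equations and quasiminimizers was observed by Martio \cite{Ma2}, and our test function is the one from Picone's identity \cite{AHu}. For sufficiency, we compare a quasiminimizer with multiples of a capacitary potential, and obtain an ordinary differential inequality with the endpoint exponent.

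Section~\ref{sec:prelim} collects the background material and the potential estimates. Sections~\ref{sec:suff} and~\ref{sec:nec} contain the two halves of Theorem~\ref{thm:main}, and the corollaries are derived in Section~\ref{sec:fill}.

\section{Preliminaries}\label{sec:prelim}

We write $A\lesssim B$ if $A\le CB$, and $A\simeq B$ if $A\lesssim B\lesssim A$. The constants $C$ and $c$ may depend on $p$, $Q$, $X$, $\Omega$ and $x_0$. They never depend on a scale, or on the parameters $K$, $M$, $\eps$, $T$ introduced later. We put $p'=p/(p-1)$.

\subsection{Newtonian spaces and quasiminimizers}

We use the following standard facts from \cite{BB}. The space $X$ is proper and connected, and $C_p$ is an outer capacity. For $U$ open, $N_0^{1,p}(U)$ consists of the functions in $N^{1,p}(X)$ vanishing quasi-everywhere (q.e.) outside $U$. An inequality between Newtonian functions that holds a.e.\ in an open set holds q.e.\ there. Quasi-every point is a Lebesgue point of a Newtonian function. If $U$ is bounded and $C_p(X\setminus U)>0$, then the Friedrichs inequality $\|\zeta\|_p\le C_U\|g_\zeta\|_p$ holds on $N_0^{1,p}(U)$.

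A function is a \emph{$Q$-quasisuperminimizer} if \eqref{eq:qm} holds for $\phii\ge0$. It suffices to test with bounded $\phii$ of compact support \cite{AB}. There are $\sigma>0$ and $\Lambda\ge2$ such that, for small balls $B$ and $Q$-quasisuperminimizers $u$ in $\Lambda B$,
\begin{equation}\label{eq:harnack}
\esssup_Bu_-\lesssim\Big(\fint_{2B}u_-^p\,d\mu\Big)^{1/p},\qquad
\Big(\fint_Bu^\sigma d\mu\Big)^{1/\sigma}\lesssim\essinf_Bu\quad\text{if }u\ge0\text{ in }\Lambda B.
\end{equation}
See \cite[Sections~4 and~7]{KS}, and \cite{BMar} for the dilation constant.

\begin{lem}\label{lem:trunc}
Let $U\subset U'$ be open. Suppose that $u\in N^{1,p}_\loc(U')$ is a $Q$-quasisuperminimizer in $U$, and that $u\ge l$ q.e.\ in $U'\setminus U$ for some $l\in\R$. Then $\min\{u,l\}$ is a $Q$-quasisuperminimizer in $U'$.
\end{lem}

\begin{proof}
Given a compactly supported test function $\phii\ge0$ in $U'$, test $u$ with $\phii'=\min\{\phii,(l-u)_+\}\in N^{1,p}_0(U)$. On $\{\phii'>0\}=\{\phii>0,\ u<l\}$ we have $u+\phii'=\min\{u+\phii,l\}$, so $g_{u+\phii'}\le g_{u+\phii}$ there. On $\{u\ge l\}$ the function $\min\{u,l\}$ has zero upper gradient a.e.
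\end{proof}

\subsection{Fluxes and potentials}

By Cheeger's theorem \cite{Ch}, there is a linear operator $\nabla$ from $N^{1,p}_\loc$ to $\R^N$-valued functions which is local and obeys the product and chain rules. There is also a measurable family of norms $|\cdot|_x$ on $\R^N$ with $|\nabla u(x)|_x=g_u(x)$ a.e. These norms are uniformly comparable to a measurable family of inner product norms, but they need not be smooth or strictly convex. As in \cite{GM}, we therefore use subdifferentials.

A \emph{flux} of $u$ is a measurable vector field $F$ such that, a.e.,
\[
F\cdot\nabla u=g_u^p,\qquad |F\cdot\xi|\le g_u^{p-1}|\xi|_x\quad\text{for all }\xi\in\R^N.
\]
The fluxes of $u$ form the subdifferential of $\xi\mapsto\frac1p\int|\xi|_x^p\,d\mu$ at $\nabla u$. If $F_i$ is a flux of $u_i$, then
\begin{equation}\label{eq:monotone}
(F_1-F_2)\cdot\nabla(u_1-u_2)\ge(g_{u_1}^{p-1}-g_{u_2}^{p-1})(g_{u_1}-g_{u_2})\ge0.
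\end{equation}

From now on, unless stated otherwise, we assume that $C_p(\{x_0\})=0$. By countable subadditivity there is $R_0>0$ such that $\Omega_0=\Omega\cup B_{R_0}$ satisfies $C_p(X\setminus\Omega_0)>0$. Write $\vcap(E)=\vcap_p(E,\Omega_0)$. For $E\subset B_{R_0/2}$ we have $\vcap(E)\simeq C_p(E)$, and $\vcap$ is outer on such sets.

A positive bounded functional on $N^{1,p}_0(\Omega_0)$ is given by a Radon measure $\nu$ which does not charge sets of capacity zero \cite{BMS}. We say that such a measure has \emph{finite energy}. A function $0\le V\in N^{1,p}_0(\Omega_0)$ is a \emph{potential of $\nu$} if it has a flux $F$ with
\begin{equation}\label{eq:potential}
\int F\cdot\nabla\zeta\,d\mu=\int\zeta\,d\nu\qquad\text{for all }\zeta\in N^{1,p}_0(\Omega_0).
\end{equation}
Potentials exist: take a nonnegative minimizer of $\frac1p\int g_V^p\,d\mu-\int V\,d\nu$, and apply the chain and sum rules for subdifferentials of continuous convex functionals. Testing with $\min\{V,t\}$ gives
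\begin{equation}\label{eq:levels}
\int_{\{V<t\}}g_V^p\,d\mu\le t\,\nu(X),\qquad t>0.
\end{equation}

The same rules apply to the capacitary potential $V$ of a set $E\Subset\Omega_0$, which satisfies $0\le V\le1$ and $V=1$ q.e.\ on $E$. They give a flux $F$ with $\int F\cdot\nabla(\zeta-V)\,d\mu\ge0$ whenever $\zeta\in N_0^{1,p}(\Omega_0)$ and $\zeta\ge1$ q.e.\ on $E$. Hence $V$ is a potential of a measure $\nu_E$ supported in $\overline E$, the integrals in \eqref{eq:potential} vanish when $\zeta=0$ q.e.\ on $E$, and $\nu_E(X)=\vcap(E)$.

\subsection{Wolff potential estimates}

The Wolff potential of $\nu$ is
\[
W^\nu(x,r)=\int_0^r\left(\frac{t\,\nu(B(x,t))}{\mu(B(x,t))}\right)^{1/(p-1)}dt.
\]
We use the metric version of the estimates of Kilpel\"ainen and Mal\'y \cite{KM}.

\begin{thm}[\cite{BMS,Ha}]\label{thm:wolff}
Let $\|\cdot\|_x$ be a measurable family of inner product norms with $C_*^{-1}|\xi|_x\le\|\xi\|_x\le C_*|\xi|_x$. Let $0\le V\in N^{1,p}(U)$, and let $\nu$ be a Radon measure such that
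\[
\int\|\nabla V\|_x^{p-2}\langle\nabla V,\nabla\zeta\rangle_x\,d\mu=\int\zeta\,d\nu
\]
for all Lipschitz $\zeta$ with compact support in $U$. Then for a.e.\ $x$, and all $r<\diam(X)/(10\Lambda)$ with $B(x,\Lambda r)\subset U$,
\[
C^{-1}W^\nu(x,r)\le V(x)\le C\Big(\essinf_{B(x,r)}V+W^\nu(x,\Lambda r)\Big).
\]
The constants $C$ and $\Lambda$ depend only on $p$, $C_*$, and the doubling and Poincar\'e constants.
\end{thm}

This theorem applies to our potentials, once the inner product is adapted to the flux. Start with any inner product norms $\|\cdot\|_{0,x}$ uniformly comparable to $|\cdot|_x$, and keep them where $g_V=0$. Elsewhere put $\ell(\xi)=g_V^{1-p}F\cdot\xi$ and
\[
\|\xi\|_x^2=\ell(\xi)^2+\big\|\xi-\ell(\xi)\nabla V/g_V\big\|_{0,x}^2.
\]
Since $|\ell(\xi)|\le|\xi|_x$, these norms are comparable to $|\cdot|_x$ with a constant independent of $V$. Since $\ell(\nabla V)=g_V$, we have $\|\nabla V\|_x^{p-2}\langle\nabla V,\xi\rangle_x=F\cdot\xi$.

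We use a single $\Lambda$ for \eqref{eq:harnack} and Theorem~\ref{thm:wolff}. Fix $R<\min\{1,R_0,\diam X\}/(10\Lambda)$ and write $W^\nu(x)=W^\nu(x,R)$.

\begin{lem}\label{lem:wolff}
There is $C_0\ge1$ such that every potential $V$ of a finite energy measure $\nu$ supported in $B_{R/4}$ satisfies
\[
C_0^{-1}W^\nu\le V\le C_0W^\nu\qquad\text{a.e.\ in }B_{R/4}.
\]
\end{lem}

\begin{proof}
Apply Theorem~\ref{thm:wolff} with $r=R$ for the lower bound and with $r=R/\Lambda$ for the upper bound. By \eqref{eq:levels} and the Friedrichs inequality, $\essinf_{B(x,R/\Lambda)}V\lesssim\nu(X)^{1/(p-1)}$. This is $\lesssim W^\nu(x)$, because $B(x,t)$ contains the support of $\nu$ for $t\ge R/2$.
\end{proof}

Doubling gives $G(r/2)\lesssim G(r)$ and $(r^p/\mu(B_r))^{1/(p-1)}\lesssim G(r)$ for $r\le1/2$. It also gives, for $r\le R/20$ and $d(x,x_0)\le8r$,
\begin{equation}\label{eq:tail}
\nu(\overline{B_r})^{1/(p-1)}G(r)\lesssim W^\nu(x)-W^\nu(x,r)\lesssim\nu(X)^{1/(p-1)}G(r).
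\end{equation}

\begin{lem}\label{lem:capacity}
Let $r\le R/20$. If $\zeta\in N_0^{1,p}(\Omega_0)$ and $\zeta\ge1$ on a measurable set $S\subset B_r$, then
\[
\int g_\zeta^p\,d\mu\gtrsim\frac{\mu(S)}{\mu(B_r)}\,G(r)^{1-p}.
\]
\end{lem}

\begin{proof}
Let $V$ be a potential of $\mu|_S$. By Lemma~\ref{lem:wolff} and \eqref{eq:tail}, a.e.\ on $S$ we have
\[
V\lesssim r^{p'}+\mu(B_r)^{1/(p-1)}G(r)\lesssim\mu(B_r)^{1/(p-1)}G(r).
\]
Hence $\int g_V^p\,d\mu=\int_SV\,d\mu\lesssim\mu(S)\mu(B_r)^{1/(p-1)}G(r)$. Combine this with $\mu(S)\le\int F\cdot\nabla\zeta\,d\mu\le\|g_V\|_p^{p-1}\|g_\zeta\|_p$.
\end{proof}

\subsection{Choice of scales}

Since $\vcap(B_r)\to0$ as $r\to0$, Lemma~\ref{lem:capacity} shows that $G(r)\to\infty$. For a large number $K$, define $r_j$ by $G(r_j)=K^j$, and put
\[
D_j=B_{r_j},\qquad\tau_j=K^j\vcap(\overline{D_j}\setminus\Omega)^{1/(p-1)}.
\]
We only consider $j\ge j_0$, where $r_{j_0}\le R/100$. As $G(r/2)\lesssim G(r)$, we have $r_{j+1}\le r_j/(100\Lambda)$ when $K$ is large.

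The part of the integral in \eqref{eq:criterion} over $(r_{j+1},r_j)$ lies between multiples of $\tau_{j+1}^\beta$ and $\tau_j^\beta$, with factors that do not depend on $j$. Thus, for every such $K$,
\begin{equation}\label{eq:series}
\eqref{eq:criterion}\text{ holds}\quad\Longleftrightarrow\quad\sum_j\tau_j^\beta=\infty.
\end{equation}

\section{Proof of Theorem~\ref{thm:main}: sufficiency}\label{sec:suff}

\subsection{Comparison with a capacitary potential}

\begin{lem}\label{lem:ode}
Let $V$ be the capacitary potential of a compact set $E\subset B_{R/4}$, let $l\ge0$, and suppose that $v=(V-l)_+$ has compact support in an open set $U\subset\Omega_0$. Let $u\ge0$ be a $Q$-quasisuperminimizer in $U$ with $u\ge1$ q.e.\ on $E\cap U$. Put $\phii_k=(kv-u)_+$. If $Q>1$, then
\[
\int g_{\phii_k}^p\,d\mu\lesssim k^{p+1/(\beta-1)}\vcap(E),\qquad0<k\le1/2.
\]
If $Q=1$, then $\phii_{1/2}=0$.
\end{lem}

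\begin{proof}
Suppose first that $Q>1$. For $0<k\le1$ let
\[
\Gamma_k=\{u<kv\},\qquad b(k)=\int_{\Gamma_k}g_v^p\,d\mu,\qquad I(k)=\int_0^kt^{p-1}b(t)\,dt.
\]
The function $\phii_k$ belongs to $N_0^{1,p}(U)$ and vanishes q.e.\ on $E$. Also $\nabla v=\nabla V$ a.e.\ on $\Gamma_k$. Let $F$ be the flux of $V$ from Section~\ref{sec:prelim}. Using $\phii_k$ as a test function for $V$ and for $u$, we get
\begin{equation}\label{eq:two}
\int_{\Gamma_k}F\cdot\nabla u\,d\mu=k\,b(k),\qquad\int_{\Gamma_k}g_u^p\,d\mu\le Qk^pb(k).
\end{equation}
Let $s=u/v$ on $\Gamma_1$, so that $\Gamma_k=\{s<k\}$. By Fubini's theorem and the first relation in \eqref{eq:two},
\begin{align*}
\int_{\Gamma_k}s^{p-1}F\cdot\nabla u\,d\mu&=\int_0^k(p-1)t^{p-2}\big(kb(k)-tb(t)\big)\,dt=k^pb(k)-(p-1)I(k),\\
\int_{\Gamma_k}s^pg_v^p\,d\mu&=\int_0^kpt^{p-1}\big(b(k)-b(t)\big)\,dt=k^pb(k)-pI(k).
\end{align*}
Young's inequality gives $g_u^p\ge p(\beta s)^{p-1}F\cdot\nabla u-(p-1)(\beta s)^pg_v^p$. Integrating over $\Gamma_k$ and using the second relation in \eqref{eq:two}, we obtain
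\[
p(p-1)\beta^{p-1}(\beta-1)I(k)\le\big(Q-p\beta^{p-1}+(p-1)\beta^p\big)k^pb(k).
\]
By \eqref{eq:beta}, the coefficient on the right equals $p(p-1)\beta^{p-1}(\beta-1)^2/(1+p(\beta-1))$. With $\gamma=1/(\beta-1)$, this says that
\[
(p+\gamma)I(k)\le k^pb(k)=kI'(k)\qquad\text{for a.e.\ }k.
\]
So $k^{-p-\gamma}I(k)$ is nondecreasing, and
\begin{equation}\label{eq:I}
I(k)\le k^{p+\gamma}I(1)\le k^{p+\gamma}\vcap(E).
\end{equation}
For $k\le1/2$, \eqref{eq:two} and the monotonicity of $b$ give $\int g_{\phii_k}^p\,d\mu\lesssim k^pb(k)\lesssim I(2k)$. This proves the first claim.

If $Q=1$, then $u$ is a $Q'$-quasisuperminimizer for every $Q'>1$, so \eqref{eq:I} holds for every $\gamma>0$. Hence $I(3/4)=0$ and $b(1/2)=0$. By \eqref{eq:two} and the Friedrichs inequality, $\phii_{1/2}=0$.
\end{proof}

\subsection{Decay at the boundary}

\begin{prop}\label{prop:decay}
Let $K$ be sufficiently large and $j>j_0$. If $u\ge0$ is a $Q$-quasisuperminimizer in $D_{j-1}$ with $u\ge1$ q.e.\ on $\overline{D_j}\setminus\Omega$, then $\essinf_{D_j}u\gtrsim\tau_j^\beta$.
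\end{prop}

\begin{proof}
We may assume that $\tau_j>0$. Let $V$ be the capacitary potential of $E=\overline{D_j}\setminus\Omega$, so that $\nu_E(X)=(\tau_jK^{-j})^{p-1}$. By Lemma~\ref{lem:wolff} and \eqref{eq:tail} with $r=r_j$, we have $V\ge2c_1\tau_j$ a.e.\ in $D_j$ for some $c_1>0$. In particular $\tau_j\lesssim1$.

The same estimates with $r=r_{j-1}/8$ give $V\lesssim\tau_j/K$ a.e.\ in the annulus $r_{j-1}/4<d(x,x_0)<r_{j-1}$. So for large $K$, the function $v=(V-c_1\tau_j)_+$ vanishes in this annulus. The product of $v$ and the indicator of $X\setminus B_{r_{j-1}/2}$ is then a test function in \eqref{eq:potential} that vanishes on $E$. Hence it has zero energy, and it is zero. Thus $v$ has compact support in $D_{j-1}$, and $v\ge c_1\tau_j$ in $D_j$. If $Q=1$, Lemma~\ref{lem:ode} completes the proof.

Let $Q>1$ and $t>\essinf_{D_j}u$. By \eqref{eq:harnack}, $u\le C_2t$ on a subset of $D_j$ of at least half its measure. Put $k=2C_2t/(c_1\tau_j)$. If $k>1/2$, then $t\gtrsim\tau_j\gtrsim\tau_j^\beta$. Otherwise $\phii_k\ge c_1k\tau_j/2$ on that subset, and Lemmas~\ref{lem:capacity} and~\ref{lem:ode} give
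\[
(k\tau_j)^pK^{-j(p-1)}\lesssim\int g_{\phii_k}^p\,d\mu\lesssim k^{p+1/(\beta-1)}\tau_j^{p-1}K^{-j(p-1)}.
\]
Thus $k\gtrsim\tau_j^{\beta-1}$, and again $t\simeq k\tau_j\gtrsim\tau_j^\beta$.
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem~\ref{thm:main}]
Let $f$ and $u$ be as in the definition of $Q$-regularity, and extend $u$ by $f$ outside $\Omega$. Fix $l<f(x_0)$ and put $w=(l-u)_+$. In a ball about $x_0$ where $f>l$, the function $w$ vanishes q.e.\ outside $\Omega$, and $-w$ is a $Q$-quasisuperminimizer by Lemma~\ref{lem:trunc}. By \eqref{eq:harnack}, $w$ is bounded near $x_0$. We claim that $\esssup_{B_r}w\to0$ as $r\to0$.

If $C_p(\{x_0\})>0$, then $w(x_0)=0$ and $x_0$ is a Lebesgue point of $w$. The claim then follows from the first estimate in \eqref{eq:harnack}.

Otherwise let $\omega_j=\esssup_{D_j}w$, which we may assume to be positive. For large $j$, Proposition~\ref{prop:decay} applies to $1-w/\omega_{j-1}$ and gives $\omega_j\le(1-c\tau_j^\beta)\omega_{j-1}$. The claim follows from \eqref{eq:series}.

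Since $l<f(x_0)$ was arbitrary, $\liminf_{\Omega\ni x\to x_0}u(x)\ge f(x_0)$. Applying this to $-u$ finishes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}: necessity}\label{sec:nec}

Throughout this section, $\kappa=(p-1)(1-1/\beta)$.

\subsection{A Riccati type inequality}

Let $m$ be locally Lipschitz in an open set $U$. Let $u\in N^{1,p}_\loc(U)$ have a flux $F$, and suppose that $u-m$ is locally bounded below by positive constants. We consider the condition
\begin{equation}\label{eq:R}
\int F\cdot\nabla\zeta\,d\mu+\int\frac{\kappa g_u^p-(p-1)g_u^{p-1}g_m}{u-m}\,\zeta\,d\mu\ge0
\end{equation}
for all bounded $0\le\zeta\in N^{1,p}(X)$ with compact support in $U$. This condition is linear in $\zeta$, so a partition of unity shows that it is local.

\begin{lem}\label{lem:R}
If \eqref{eq:R} holds in $U$, then $u$ is a $Q$-quasisuperminimizer in $U$.
\end{lem}

\begin{proof}
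Let $\phii\ge0$ be a bounded test function with compact support. Put
\[
\psi=u+\phii,\qquad y=1+\frac{\phii}{u-m},\qquad\zeta=\frac{(u-m)(y^p-1)}p.
\]
Then $y$ is bounded and $\zeta$ is admissible in \eqref{eq:R}. With $e(y)=\frac1p((p-1)y^p+1)-y^{p-1}$, the chain rule gives $\nabla\zeta=y^{p-1}\nabla\phii-e(y)\nabla(u-m)$. Hence
\[
F\cdot\nabla\zeta=y^{p-1}F\cdot\nabla\psi-\frac{(p-1)y^p+1}p\,g_u^p+e(y)F\cdot\nabla m.
\]
As $y\ge1$, we have $0\le e(y)\le(p-1)\zeta/(u-m)$. So the last term is dominated by the term containing $g_m$ in \eqref{eq:R}. The integrands in \eqref{eq:R} vanish a.e.\ on $\{\phii=0\}$, and $p-1-\kappa=(p-1)/\beta$. Therefore
\[
\int_{\{\phii>0\}}\Big(\frac{p-1}{p\beta}\,y^p+\frac{1+\kappa}p\Big)g_u^p\,d\mu\le\int_{\{\phii>0\}}(yg_u)^{p-1}g_\psi\,d\mu.
\]
By Young's inequality, $(yg_u)^{p-1}g_\psi\le\frac{p-1}{p\beta}(yg_u)^p+\frac1p\beta^{p-1}g_\psi^p$. The terms with $y^p$ cancel, and $\beta^{p-1}/(1+\kappa)=Q$ by \eqref{eq:beta}.
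\end{proof}

\begin{lem}\label{lem:min}
Suppose that $(u_1,F_1)$ and $(u_2,F_2)$ satisfy \eqref{eq:R} in $U$ with the same $m$. Then so does $\min\{u_1,u_2\}$, with the flux equal to $F_1$ on $\{u_1\le u_2\}$ and to $F_2$ elsewhere.
\end{lem}

\begin{proof}
For $t>0$ let $\theta_t=1-\min\{(u_1-u_2)_+/t,1\}$. Test the first inequality with $\theta_t\zeta$ and the second with $(1-\theta_t)\zeta$, and add. The term $\int\zeta(F_1-F_2)\cdot\nabla\theta_t\,d\mu$ is nonpositive by \eqref{eq:monotone}, so it can be dropped. Now let $t\to0$ and use dominated convergence.
\end{proof}

We replace the power $t^\beta$ by a comparable function that leaves room for the term with $g_m$. Let $\Phi:[0,\infty)\to[1,\infty)$ solve
\[
\Phi'=\frac{\Phi^{1-1/\beta}}{2-\Phi^{-1/(p-1)}},\qquad\Phi(0)=1.
\]
The denominator lies between $1$ and $2$. Hence
\begin{equation}\label{eq:Phi}
\begin{gathered}
\Big(1+\frac t{2\beta}\Big)^\beta\le\Phi(t)\le\Big(1+\frac t\beta\Big)^\beta,\qquad\frac12\le\Phi'\le\Phi^{1-1/\beta},\\
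\frac1{2(1+t)}\le\frac{\Phi'(t)}{\Phi(t)}\le1,\qquad(p-1)\frac{\Phi''}{(\Phi')^2}\le\frac\kappa\Phi-\frac1{2\Phi^{p'}}.
\end{gathered}
\end{equation}
The last inequality follows by differentiating $\log\Phi'$ with respect to $\Phi$.

\begin{lem}\label{lem:piece}
There is $C_1=C_1(p)$ with the following property. Let $V$ be a bounded potential of $\nu$, let $a>0$ and $\bar m\in\R$, and put $u=\bar m+a\Phi(V)$. Suppose that in an open set $U\subset\Omega_0$,
\[
\bar m\le m\le\bar m+a/2\qquad\text{and}\qquad d\nu\ge C_1(g_m/a)^p\,d\mu.
\]
Then $u$ satisfies \eqref{eq:R} in $U$, with the flux $F=(a\Phi'(V))^{p-1}F_V$, where $F_V$ is the flux in \eqref{eq:potential}.
\end{lem}

\begin{proof}
Write $H=\Phi(V)\ge1$. Testing \eqref{eq:potential} with $(a\Phi'(V))^{p-1}\zeta$ and using \eqref{eq:Phi}, we get
\[
\int F\cdot\nabla\zeta\,d\mu+\int\frac{\kappa g_u^p}{aH}\,\zeta\,d\mu\ge\int\frac{g_u^p}{2aH^{p'}}\,\zeta\,d\mu+\Big(\frac a2\Big)^{p-1}\int\zeta\,d\nu.
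\]
We have $aH/2\le u-m\le aH$ in $U$. So the left side only increases if $aH$ is replaced by $u-m$. By Young's inequality,
\[
\frac{(p-1)g_u^{p-1}g_m}{u-m}\le\frac{2(p-1)g_u^{p-1}g_m}{aH}\le\frac{g_u^p}{2aH^{p'}}+C(p)\frac{g_m^p}a.
\]
It suffices to take $C_1=2^{p-1}C(p)$.
\end{proof}

\subsection{Construction of a barrier}

\begin{prop}\label{prop:barrier}
Suppose that $C_p(\{x_0\})=0$ and that \eqref{eq:criterion} fails. Then there are $\rho>0$ and $\bar u\in N^{1,p}_\loc(X)$, with $0\le\bar u\le1$, such that:
\begin{enumerate}
\item[(i)] $\bar u$ is a $Q$-quasisuperminimizer in $\Omega$;
\item[(ii)] $\bar u=1$ q.e.\ in $B_\rho\setminus\Omega$;
\item[(iii)] for every $r>0$, the set $\{x\in\Omega\cap B_r:\bar u(x)\le1/2\}$ has positive measure.
\end{enumerate}
\end{prop}

\begin{proof}
We use parameters $M$, $K$, $\eps\le1/10$ and $T$, to be chosen in this order in Step~2. By \eqref{eq:series}, $\sum\tau_j^\beta<\infty$ for every large $K$. Define the shells and annuli
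\begin{gather*}
S_j=\{r_j/2<d(\cdot,x_0)<2r_j\},\qquad S_j'=\{3r_j/4<d(\cdot,x_0)<5r_j/4\},\\
A_j=\{r_{j+1}<d(\cdot,x_0)<r_j\}.
\end{gather*}
The shells $S_j$ are pairwise disjoint, and $B(x,r_j/4)\subset S_j$ for $x\in S_j'$.

\smallskip
\emph{Step 1: the pieces.} Put $\tau_j'=\tau_j+2^{-j}$. Choose open sets $O_j$ with
\[
\overline{D_j}\setminus\Omega\subset O_j\subset B_{2r_j},\qquad\vcap(O_j)\le(\tau_j'K^{-j})^{p-1}.
\]
By Lemma~\ref{lem:wolff}, $W^{\nu_{O_j}}\ge C_0^{-1}$ a.e.\ in $O_j$, and $W^{\nu_{O_j}}\le C_0$ a.e.\ in $B_{R/4}$. For $j>j_0$ define
\[
a_j=\sum_{i>j_0}\Big(1+\frac\eps{100}\Big)^{-|i-j|}(T\tau_{i-1}')^\beta,\qquad
\lambda_j=\big(2\beta C_0^2a_j^{-1/\beta}\big)^{p-1}\nu_{O_{j-1}}.
\]
Then $\sum a_j<\infty$ and $a_{j\pm1}\le(1+\eps/100)a_j$. Since $a_j\ge(T\tau_{j-1}')^\beta$, we also have $\lambda_j(X)^{1/(p-1)}\lesssim K^{1-j}/T$.

Let $\chi_j$ be the truncation to $[0,1]$ of
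\[
\frac{G(d(\cdot,x_0))-G(r_j/2)}{G(2r_{j+1})-G(r_j/2)}.
\]
It is Lipschitz and constant on each shell $S_i$. It equals $1$ on $B_{2r_{j+1}}$ and $0$ outside $B_{r_j/2}$. For large $K$ the denominator is $\gtrsim K^{j+1}$. Summing over dyadic annuli gives
\[
\int g_{\chi_j}^p\,d\mu\lesssim K^{-(j+1)p}G(r_{j+1})=K^{-(j+1)(p-1)}.
\]

Let $\pi_j$ be the multiple of $\mu|_{B_{r_{j+1}/2}}$ with total mass $(M\eps K^{-j-1})^{p-1}$. With $L=(2C_0^2)^{p-1}$ and $j\ge j_0+2$, put
\[
\nu_j=\lambda_j+L\lambda_{j-1}|_{S_{j-1}}+L\lambda_{j+1}|_{S_{j+1}}+\pi_j+C_1(2\eps)^p\big(g_{\chi_{j-1}}^p+g_{\chi_j}^p\big)\mu.
\]
This measure has finite energy and is supported in $B_{R/4}$. It satisfies
\begin{equation}\label{eq:mass}
K^j\nu_j(X)^{1/(p-1)}\lesssim\frac{K^2}T+\frac{M\eps}K+\eps^{p'}.
\end{equation}
Let $V_j$ be a potential of $\nu_j$. The function $W^{\nu_j}$ is essentially bounded in $B_{R/4}$, so $V_j\le t$ q.e.\ in $B_{R/4}$ for some finite $t$. Testing \eqref{eq:potential} with $(V_j-t)_+$ shows that $V_j\le t$ q.e.\ in $X$.

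Let $j_1\ge j_0+2$ be a large index. For $j\ge j_1$ define
\[
m_{j_1}=0,\qquad m_{j+1}=m_j+\eps a_j,\qquad u_j=m_j+a_j\Phi(V_j).
\]
Almost everywhere in $O_{j-1}$ we have $V_j\ge C_0^{-1}W^{\lambda_j}\ge2\beta a_j^{-1/\beta}$. By \eqref{eq:Phi},
\begin{equation}\label{eq:one}
u_j\ge1\qquad\text{q.e.\ in }O_{j-1}.
\end{equation}

\smallskip
\emph{Step 2: neighboring pieces cross.} We show that, for a suitable choice of the parameters,
\begin{equation}\label{eq:cross}
u_j<u_{j+1}\quad(j\ge j_1),\qquad u_j<u_{j-1}\quad(j>j_1)\qquad\text{a.e.\ in }S_j'.
\end{equation}
For $x\in S_j'$ put $w(x)=W^{\lambda_j}(x,r_j/4)$. On $S_j$ we have $\nu_j=\lambda_j$ and $\nu_{j\pm1}\ge L\lambda_j$. Moreover, $\nu_{j-1}(D_j)\ge(M\eps K^{-j})^{p-1}$. Apply Lemma~\ref{lem:wolff} and \eqref{eq:tail}, the latter with $r=r_j/4$ for $V_j$ and with $r=r_j$ for $V_{j-1}$. Together with \eqref{eq:mass}, this gives, a.e.\ in $S_j'$,
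\[
V_j\le C_0w+\delta,\qquad V_{j+1}\ge2C_0w,\qquad V_{j-1}\ge2C_0w+cM\eps,
\]
where $\delta=C(K^2/T+M\eps/K+\eps^{p'})$.

Choose $M$ with $cM\ge5$. Then choose $K$ large, $\eps$ small and $T$ large, in this order, so that $\delta\le\eps/100$. We obtain
\[
V_{j+1}\ge2V_j-\eps/50,\qquad V_{j-1}\ge2V_j+4\eps.
\]
By \eqref{eq:Phi}, $\log\Phi$ is $1$-Lipschitz, and $\Phi(t)/\Phi(s)\ge\big((1+t)/(1+s)\big)^{1/2}$ for $t\ge s$.

If $V_j\ge1$, then $1+V_{j+1}\ge\frac54(1+V_j)$. So $\Phi(V_{j+1})\ge1.1\,\Phi(V_j)$, and $u_{j+1}>u_j$. If $V_j<1$, then $\Phi(V_j)<3$ and $\Phi(V_{j+1})\ge(1-\eps/50)\Phi(V_j)$. Hence
\[
u_{j+1}-u_j\ge a_j\Big(\eps-\frac{3\eps}{100}\Phi(V_j)\Big)>0.
\]
Finally, $1+V_{j-1}\ge(1+4\eps)(1+V_j)$, so $\Phi(V_{j-1})\ge(1+3\eps/2)\Phi(V_j)$. Since $\Phi\ge1$,
\[
u_j\le m_{j-1}+a_{j-1}\Big(1+\eps+\frac\eps{100}\Big)\Phi(V_j)<u_{j-1}.
\]
This proves \eqref{eq:cross}.

\smallskip
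\emph{Step 3: pasting.} Define $u$ on $X\setminus\{x_0\}$ by
\[
u=u_{j_1}\ \text{ outside }\overline{D_{j_1}},\qquad u=u_j\ \text{ in }S_j',\qquad u=\min\{u_j,u_{j+1}\}\ \text{ in }A_j\qquad(j\ge j_1).
\]
These open sets cover $X\setminus\{x_0\}$. By \eqref{eq:cross}, the definitions agree on overlaps. So do the fluxes given by Lemmas~\ref{lem:piece} and~\ref{lem:min}, because the inequalities in \eqref{eq:cross} are strict. Put
\[
m=m_{j_1+1}+\sum_{i\ge j_1}\eps a_{i+1}\chi_i.
\]
Let $U_j=\{r_{j+1}<d(\cdot,x_0)<r_{j-1}\}$ for $j>j_1$, and let $U_{j_1}=\Omega_0\cap\{d(\cdot,x_0)>r_{j_1+1}\}$. In $U_j$ we have
\[
m_j\le m\le m_{j+2}\le m_j+a_j/2,\qquad g_m^p\le(2\eps a_j)^p\big(g_{\chi_{j-1}}^p+g_{\chi_j}^p\big).
\]
By Lemma~\ref{lem:piece} and the last term in $\nu_j$, the function $u_j$ satisfies \eqref{eq:R} in $U_j$.

Now $S_j'\subset U_j$ and $A_j\subset U_j\cap U_{j+1}$. Lemma~\ref{lem:min} and locality show that $u$ satisfies \eqref{eq:R} in $\Omega_0\setminus\{x_0\}$, which contains $\Omega$. By Lemmas~\ref{lem:R} and~\ref{lem:trunc}, $\bar u=\min\{u,1\}$ satisfies (i). Property (ii), with $\rho=r_{j_1}$, follows from \eqref{eq:one}.

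\smallskip
\emph{Step 4: behavior at $x_0$.} By \eqref{eq:mass} and the choice of the parameters, $\nu_j(X)\lesssim K^{-j(p-1)}$. We take $j_1$ so large that $a_j\le1$ for $j\ge j_1$. On $\{u_j<1\}$, \eqref{eq:Phi} gives $V_j<2\beta a_j^{-1/\beta}$ and $a_j\Phi'(V_j)\le a_j^{1/\beta}$. By \eqref{eq:levels},
\[
\int_{\{u_j<1\}}g_{u_j}^p\,d\mu\lesssim a_j^{(p-1)/\beta}\nu_j(X)\lesssim K^{-j(p-1)}.
\]
These bounds are summable and $C_p(\{x_0\})=0$, so $\bar u\in N^{1,p}_\loc(X)$.

As $X$ is connected, $S_j'$ contains a ball of radius $r_j/4$, so $\mu(S_j')\gtrsim\mu(B_{2r_j})$. Suppose that $V_j\ge t>0$ a.e.\ in $S_j'$. Then Lemma~\ref{lem:capacity}, applied to $\min\{V_j/t,1\}$, and \eqref{eq:levels} give $K^{-j(p-1)}\lesssim t^{1-p}\nu_j(X)$. Thus $t\lesssim1$. Consequently, on a subset of $S_j'$ of positive measure,
\[
u=u_j\le m_j+Ca_j\le C\sum_{i\ge j_1}a_i.
\]
This is at most $1/2$ if $j_1$ is large. For $j>j_1$, property (ii) shows that almost all of this subset lies in $\Omega$. This proves (iii).
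\end{proof}

\subsection{From the barrier to a quasiminimizer}

The last step is a variant of the pasting lemmas of A.~Bj\"orn and Martio \cite{BM}.

\begin{proof}[Proof of necessity in Theorem~\ref{thm:main}]
Let $\rho$ and $\bar u$ be as in Proposition~\ref{prop:barrier}. Take a Lipschitz function $0\le f\le1$, supported in $B_\rho$, with $f(x_0)=1$. Then $f\le\bar u$ q.e.\ outside $\Omega$. So the closed convex set
\[
\mathcal K=\{w:\ w-f\in N_0^{1,p}(\Omega),\ w\le\bar u\text{ q.e.}\}
\]
contains $\min\{f,\bar u\}$. Let $w$ minimize $\int_\Omega g_w^p\,d\mu$ over $\mathcal K$. We show that $w$ is a $Q$-quasiminimizer in $\Omega$.

Let $\phii\in N_0^{1,p}(\Omega)$. Since $w-\phii_-\in\mathcal K$,
\[
\int_{\{\phii<0\}}g_w^p\,d\mu\le\int_{\{\phii<0\}}g_{w+\phii}^p\,d\mu.
\]
Put $\psi=w+\phii_+$. The function $\min\{\psi,\bar u\}$ lies in $\mathcal K$ and equals $w$ outside $\{\phii>0\}$. Also $0\le(\psi-\bar u)_+\le\phii_+$, so $(\psi-\bar u)_+$ is a test function for $\bar u$. Therefore
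\[
\int_{\{\phii>0\}}g_w^p\,d\mu\le\int_{\{\phii>0,\ \psi\le\bar u\}}g_\psi^p\,d\mu+\int_{\{\psi>\bar u\}}g_{\bar u}^p\,d\mu\le Q\int_{\{\phii>0\}}g_\psi^p\,d\mu.
\]
Adding the two estimates gives \eqref{eq:qm}. By Proposition~\ref{prop:barrier}(iii),
\[
\liminf_{\Omega\ni x\to x_0}w(x)\le1/2<f(x_0).
\]
So $x_0$ is not $Q$-regular.
\end{proof}

\section{Hyperbolic fillings and the proofs of the corollaries}\label{sec:fill}

\subsection{The classical criterion and the examples}

\begin{proof}[Proof of Corollary~\ref{cor:wiener}]
The sufficiency of \eqref{eq:classical} is known, see \cite{JB08} and \cite[Chapter~11]{BB}. Suppose that \eqref{eq:classical} fails. The integral diverges at every point of $X\setminus\Omega$ of positive capacity \cite{BBL1}, so $C_p(\{x_0\})=0$. For small $r$, the Friedrichs inequality and a Lipschitz cutoff give
\[
C_p(B_r\setminus\Omega)\lesssim\vcap_p(B_r\setminus\Omega,B_{2r}),\qquad\vcap_p(B_r,B_{2r})\lesssim\mu(B_r)/r^p.
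\]
So for $\beta=1$, the integrand in \eqref{eq:criterion} is dominated by the one in \eqref{eq:classical}. By Theorem~\ref{thm:main}, $x_0$ is not $1$-regular.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
Points have capacity zero since $p<n$, so we use \eqref{eq:euclid}. Note that $\beta(Q)$ is strictly increasing and $\beta(1)=1$.

(i) Let $a=(p-1)/((n-p)\beta(Q_0))$. Remove from the unit ball the origin and the closed balls with centers $2^{-k}e_1$ and radii $2^{-k-2}k^{-a}$, $k\ge1$. For $r\simeq2^{-k}$ we have $C_p(B_r\setminus\Omega)\simeq r^{n-p}k^{-a(n-p)}$. So \eqref{eq:euclid} is equivalent to the divergence of $\sum k^{-\beta(Q)/\beta(Q_0)}$, that is, to $Q\le Q_0$.

(ii) A cylinder in $\R^3$ of length $r\le1$ and radius $s\le r/2$ has capacity comparable to $r/\log(r/s)$. Hence $C_2(B_r\setminus\Omega)\simeq r/\log(1/r)$, and \eqref{eq:euclid} holds exactly when $\beta=1$.

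(iii) Put $\ell_j=(2^{-jn}j^{2(p-1)})^{1/(n-p)}$, so that $\ell_{j+1}/\ell_j\to2^{-n/(n-p)}<1/2$. Start from a cube of side $\ell_j$ with $j$ large. At each stage, keep the $2^n$ corner cubes of the next side length. Let $E$ be the resulting Cantor set, and let $\Omega=B\setminus E$ for an open ball $B\supset E$.

Let $\nu$ be the measure on $E$ giving mass $2^{-jn}$ to each cube of side $\ell_j$. At points of $E$, the scales between $\ell_{j+1}$ and $\ell_j$ contribute
\[
\simeq(2^{-jn}\ell_j^{p-n})^{1/(p-1)}=j^{-2}
\]
to the Wolff potential of $\nu$. This potential is therefore bounded on $E$, and $C_p(E)>0$ by Wolff's inequality \cite[Section~4.5]{AH}.

If $P$ is a cube of side $\ell_j$ in the construction, then the Wolff potential of $\nu|_P$ is $\gtrsim1/j$ on $E\cap P$. For any finite measure $\nu'$ we have $C_p(\{W^{\nu'}>t\})\lesssim t^{1-p}\nu'(\R^n)$, see \cite[Section~6.3]{AH}. Hence
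\[
C_p(E\cap P)\lesssim2^{-jn}j^{p-1}=\ell_j^{n-p}j^{1-p}.
\]
A ball of radius $\ell_j$ meets boundedly many such cubes. So at every point of $E$, the integral in \eqref{eq:euclid} is dominated near $0$ by $\sum j^{-\beta}$, which is finite for $Q>1$.
\end{proof}

\subsection{Uniformized hyperbolic fillings}

For $E\subset\overline Z$, the capacity $\BCap_{\alpha,p}(E)$ is the infimum of $\|u\|^p_{B^\alpha_{p,p}(\overline Z)}$ over the functions with $u\ge1$ in a neighborhood of $E$. We take for $(Y,d_Y,\mu)$ the completed uniformized hyperbolic filling of $\overline Z$ from \cite{BBS}, with the measure chosen so that $\nu_Z$ has codimension $p(1-\alpha)$. By \cite[Theorem~1.1 and Proposition~13.2]{BBS}, it has the following properties:
\begin{enumerate}
\item[(a)] $Y$ is compact, $\mu$ is doubling, and $Y$ supports a $1$-Poincar\'e inequality;
\item[(b)] $\overline Z$ is bi-Lipschitz equivalent to a closed nowhere dense subset of $Y$, with which we identify it;
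\item[(c)] $\mu(B(\xi,t))\simeq t^{p(1-\alpha)}\nu_Z(B(\xi,t))$ for $\xi\in\overline Z$ and small $t$;
\item[(d)] $C_p(E)\simeq\BCap_{\alpha,p}(E)$ for $E\subset\overline Z$, where $C_p$ is computed in $Y$.
\end{enumerate}

\begin{proof}[Proof of Corollary~\ref{cor:besov}]
Since $Z$ is locally compact, $\partial Z$ is closed. By (a), (b) and (d), Theorem~\ref{thm:main} applies to $\Omega=Y\setminus\partial Z$, whose boundary is $\partial Z$. By (c), $|G'|\simeq|G_\alpha'|$ and $G\simeq G_\alpha$ near $0$. These functions change by bounded factors when $r$ is doubled, and the capacity of $B(\xi,r)\cap\partial Z$ is monotone in $r$. So the bi-Lipschitz change of metric does not affect the convergence of \eqref{eq:criterion}. The statement now follows from (d).
\end{proof}

\end{document}
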